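\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\tS}{\widetilde{S}}
\newcommand{\Teich}{\mathcal{T}_S}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dt}{d_{\mathcal T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\PSLtC}{\mathsf{PSL}(2,\C)}
\newcommand{\PSLtr}{\mathsf{PSL}(2,\R)}
\newcommand{\rhthree}{\mathsf{H}^3}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title[Energy and simple lengths]
{Energy of Twisted Harmonic Maps and the Simple Length Spectrum}
\author{Claude}
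\date{Autonomous unpublished manuscript}

\begin{abstract}
An isometric action $\rho$ of a closed surface group $\pi_1(S)$ on a
nonpositively curved (NPC) space has an energy function $E_\rho$ on
Teichm\"uller space. Goldman and Wentworth proved that $E_\rho$ is proper
when $\rho$ is convex cocompact. We determine $E_\rho$ up to a universal
additive error for every action on a complete $\CAT(-1)$ space: it exceeds
half the supremum of $(\text{translation length})^2/(\text{extremal length})$,
over simple multicurves, by at most $2\pi|\chi(S)|$. This constant is optimal
in every genus. For Gromov hyperbolic NPC spaces the same formula holds with a
power-saving error. We deduce a necessary and sufficient condition for
properness, the exact upper and lower growth constants of $E_\rho$, and a
distance formula valid whether or not $E_\rho$ is proper. The energy formula
and the properness criterion both fail in higher rank.
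\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Fix a closed oriented surface $S$ of genus at least two, and put
\[
\Gamma=\pi_1(S),\qquad A=2\pi|\chi(S)|.
\]
Let $\rho$ be an isometric action of $\Gamma$ on an NPC space $X$. For a
conformal structure $\sigma$ on $S$, let $E_\rho(\sigma)$ be the infimum of
the energies of the $\rho$-equivariant maps $\tS\to X$. It is the energy of
the twisted harmonic map when there is one. Goldman and Wentworth~\cite{GW}
proved that the resulting function on Teichm\"uller space,
\[
\Teich\xrightarrow{E_\rho}\R,
\]
is proper if $\rho$ is convex cocompact. They proved the converse for discrete
embeddings in $\PSLtC$.

We remove all hypotheses on $\rho$, and replace properness by an estimate for
the function itself. A \emph{weighted multicurve} is a nonzero sum
$\nu=\sum a_ic_i$ of disjoint, nonisotopic, essential simple closed curves
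with positive weights. Write $\ell_\rho(\nu)=\sum a_i\ell_\rho(c_i)$, where
$\ell_\rho$ is translation length in $X$, and write $\Ext_\sigma(\nu)$ for
extremal length. Define
\[
\Lambda_\rho(\sigma)=\frac12\sup_\nu\frac{\ell_\rho(\nu)^2}{\Ext_\sigma(\nu)} .
\]
This depends on $\rho$ only through the lengths of simple closed curves.

\begin{thmA}
Let $\rho$ be any isometric action of $\Gamma$ on a complete $\CAT(-1)$ space.
Then for every $\sigma\in\Teich$,
\[
\Lambda_\rho(\sigma)\le E_\rho(\sigma)\le\Lambda_\rho(\sigma)+2\pi|\chi(S)| .
\]
For every $S$ the constant $2\pi|\chi(S)|$ is the best possible, even among
discrete embeddings in $\PSLtC$.
\end{thmA}

The action need not be discrete, faithful or reductive, and $X$ need not be
locally compact. A complete $\R$-tree remains $\CAT(-1)$ after any rescaling,
so for trees the theorem gives $E_\rho=\Lambda_\rho$. Thus the lower bound is
also sharp.

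Estimates of this form originate with Minsky, to whom the lower bound is due.
He proved the upper bound, with an unspecified constant, for Fuchsian
representations~\cite{Minsky1} and for incompressible surfaces in hyperbolic
$3$-manifolds with a lower bound on the injectivity radius~\cite{Minsky2}. For
Fuchsian $\rho$ the constant $2\pi|\chi(S)|$ can be obtained by combining an
inequality of Tanigawa~\cite{Tanigawa} with a theorem of Dumas and
Wolf~\cite{DW}.

A convex cocompact action on an NPC space has an invariant closed convex
subset quasi-isometric to $\Gamma$. Restricting to that subset changes neither
$E_\rho$ nor $\ell_\rho$. So all convex cocompact actions are covered by the
next result.

\begin{thmB}
There is an absolute constant $K$ such that every isometric action $\rho$ of
$\Gamma$ on a $\delta$-hyperbolic NPC space satisfies
\[
0\le E_\rho-\Lambda_\rho\le K(\delta^2A)^{1/5}E_\rho^{4/5}
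\qquad\text{on }\Teich .
\]
\end{thmB}

These estimates settle the question of properness in negative curvature. Let
$\dt$ be the Teichm\"uller metric, fix $\sigma_0\in\Teich$, and let
$\ell_{\sigma_0}$ denote hyperbolic length on $\sigma_0$.

\begin{thmC}
Let $\rho$ be any isometric action of $\Gamma$ on a Gromov hyperbolic NPC
space $X$. The following are equivalent:
\begin{enumerate}
\item $E_\rho$ is proper;
\item for some $k>0$, every simple closed curve $c$ satisfies
$\ell_\rho(c)\ge k\,\ell_{\sigma_0}(c)$;
\item for some $k>0$, every $\sigma$ satisfies
$E_\rho(\sigma)\ge k\,e^{2\dt(\sigma_0,\sigma)}$.
\end{enumerate}
If $X$ is $\CAT(-1)$, they are also equivalent to compactness of the single
sublevel set $\{E_\rho\le A\}$. Whether or not these conditions hold,
\[
\liminf_{\sigma\to\infty}\frac{E_\rho(\sigma)}{e^{2\dt(\sigma_0,\sigma)}}
=\frac12\inf_{c}\frac{\ell_\rho(c)^2}{\Ext_{\sigma_0}(c)},\qquad
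\limsup_{\sigma\to\infty}\frac{E_\rho(\sigma)}{e^{2\dt(\sigma_0,\sigma)}}
=\Lambda_\rho(\sigma_0),
\]
where $c$ ranges over essential simple closed curves.
\end{thmC}

Labourie~\cite{Labourie} proved properness for well-displacing
representations, for which translation length grows linearly on all of
$\Gamma$. That simple curves suffice follows at once from Minsky's lower bound
and Kerckhoff's formula for $\dt$. The substance of the equivalence is the
necessity of (2). That condition is strictly weaker than convex cocompactness.
It holds for the simple-stable representations in $\mathsf{SO}(4,1)$ and
$\mathsf{PU}(2,1)$ constructed by Minsky--Wang~\cite{MW} and
Remfort-Aurat~\cite{RA}, which contain parabolics; see also
Tholozan--Wang~\cite{TW}. For targets which are surfaces,
Slegers~\cite{Slegers} recovered simple lengths from the energy, and
Kim--Wan--Zhang~\cite{KWZ} studied its growth along Teichm\"uller rays.

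Goldman and Wentworth also treated normal subgroups of convex cocompact
groups, where $E_\rho$ is proper only modulo a group of mapping classes. In
the hyperbolic setting there is a uniform quantitative statement which needs
no ambient group.

\begin{thmD}
There are absolute constants $K',K''$ with the following property. Let $\rho$
be any isometric action of $\Gamma$ on a $\delta$-hyperbolic NPC space. Put
$B=K'\delta^2A$ and $Z=\{E_\rho\le B\}$. Then $Z$ is nonempty, and
\[
\frac{B}{K''}\,e^{2\dt(\sigma,Z)}\le E_\rho(\sigma)\le B\,e^{2\dt(\sigma,Z)}
\qquad\text{for all }\sigma\notin Z .
\]
\end{thmD}

In particular, let $Q$ be any group of mapping classes preserving $E_\rho$.
The induced function on $\Teich/Q$ is proper exactly when $Z/Q$ is compact,
and then $1+E_\rho(\sigma)$ is comparable to $e^{2\dt(\sigma,Q\sigma_0)}$.

To prove Theorem~A we write the given $\sigma$ as the grafting of a hyperbolic
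surface $m$ along a measured lamination $\lambda$. We arrange that $m$ maps
equivariantly to $X$ with Lipschitz constant close to $1$, while $\lambda$
loses almost no length. Collapsing the grafted part then gives a map with the
required energy. The pair $(\lambda,m)$ comes from Brouwer's fixed point
theorem. The geometric input adapts an idea of Thurston~\cite{Stretch} and
Gu\'eritaud--Kassel~\cite{GK}: geodesics which are maximally stretched by a
factor greater than $1$ cannot cross. The existence of some hyperbolic surface
dominating $\rho$ is due to Deroin--Tholozan~\cite{DT1} for Riemannian targets
and to Martin-Baillon~\cite{MB} for $\CAT(-1)$ spaces.

\section*{Notation and Terminology}

An NPC space is a complete $\CAT(0)$ space. The Gromov product is
$(x|y)_w=\frac12(d(x,w)+d(y,w)-d(x,y))$. For $\delta>0$ we call $X$
\emph{$\delta$-hyperbolic} if any four points satisfy
\[
d(x,z)+d(y,w)\le\max\{d(x,y)+d(z,w),\,d(y,z)+d(x,w)\}+2\delta .
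\]
In an NPC space the translation length is
\[
\ell_\rho(\gamma)=\inf_{p\in X} d(p,\rho(\gamma)p)
=\lim_{n\to\infty}\tfrac1n\,d(q,\rho(\gamma)^nq)\qquad(q\in X).
\]
We write a point of $\Teich$ as $\sigma$ when we use its conformal structure
and as $m$ when we use its hyperbolic metric. The latter has length function
$\ell_m$ and defines a distance $d_m$ on $\tS$. The space of measured
laminations, including $0$, is $\ML$. It is a cone over a sphere, and weighted
multicurves are dense in it. The distance $\dt$ is half the logarithm of the
least dilatation.

Unless we say otherwise, $K$ denotes an absolute constant which may change
from line to line.

\section{Energy, extremal length and grafting}

This section collects the known results that we use. The energy of a Lipschitz
equivariant map $u:\tS\to X$ is
\[
\frac12\int_S\big(|u_x|^2+|u_y|^2\big)\,dx\,dy,
\]
where $x+iy$ is a conformal coordinate and $|u_x|,|u_y|$ are metric
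derivatives. This is the Korevaar--Schoen energy, normalized so that a
conformal map has energy equal to its area. The infimum $E_\rho(\sigma)$ is
the same over Lipschitz maps as over all maps of finite energy
\cite[\S2.3 and Theorem 2.6.4]{KS}. Composition with Teichm\"uller maps gives
\begin{equation}\label{eq:qi}
E_\rho(\sigma')\le e^{2\dt(\sigma,\sigma')}E_\rho(\sigma),
\end{equation}
so $E_\rho$ is continuous.

A weighted multicurve $\nu=\sum a_ic_i$ determines a Jenkins--Strebel
differential on $\sigma$, whose flat metric consists of horizontal cylinders
of heights $a_i$ about the curves $c_i$. Its area is $\Ext_\sigma(\nu)$.
Kerckhoff~\cite{Kerckhoff} showed that extremal length extends continuously to
$\Teich\times\ML$, and that
\begin{equation}\label{eq:kerckhoff}
e^{2\dt(\sigma,\sigma')}
=\sup_{c}\frac{\Ext_{\sigma}(c)}{\Ext_{\sigma'}(c)}
=\sup_{\nu}\frac{\Ext_{\sigma}(\nu)}{\Ext_{\sigma'}(\nu)} .
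\end{equation}

\begin{lemma}[Minsky~\cite{Minsky1}]\label{lem:lower}
In the flat coordinates of the Jenkins--Strebel differential of $\nu$, every
Lipschitz equivariant map $u$ satisfies
\[
\int_S|u_x|^2\,dx\,dy\ge\frac{\ell_\rho(\nu)^2}{\Ext_\sigma(\nu)} .
\]
In particular $\Lambda_\rho\le E_\rho<\infty$.
\end{lemma}

\begin{proof}
On each horizontal circle homotopic to $c_i$ we have
$\int|u_x|\,dx\ge\ell_\rho(c_i)$. Hence $\int_S|u_x|\,dx\,dy\ge\ell_\rho(\nu)$.
Apply the Cauchy--Schwarz inequality.
\end{proof}

The same argument applies to any conformal metric on $\sigma$. It shows that
the squared length of $\nu$ is at most the area times $\Ext_\sigma(\nu)$. In
particular
\begin{equation}\label{eq:lengtharea}
\ell_\sigma(\lambda)^2\le A\,\Ext_\sigma(\lambda)\qquad(\lambda\in\ML).
\end{equation}

The \emph{grafting} $\gr_\nu m$ is the conformal structure obtained by cutting
$m$ along each geodesic $c_i$ and inserting a Euclidean cylinder of height
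$a_i$. Thurston showed that grafting extends to a continuous map
$\ML\times\Teich\to\Teich$; see~\cite{KT}.

\begin{thm}[Scannell--Wolf~\cite{SW}]\label{thm:SW}
For each $\lambda\in\ML$, the map $\gr_\lambda:\Teich\to\Teich$ is a
homeomorphism.
\end{thm}

By invariance of domain, $(\lambda,m)\mapsto(\lambda,\gr_\lambda m)$ is a
homeomorphism of $\ML\times\Teich$. Therefore $\gr_\lambda^{-1}\sigma$ depends
continuously on $\lambda$.

\begin{lemma}[after Tanigawa~\cite{Tanigawa}]\label{lem:graft}
If $\sigma=\gr_\lambda m$, then $\Ext_\sigma(\lambda)\le\ell_m(\lambda)$. If
there is also an equivariant $C$-Lipschitz map $(\tS,d_m)\to X$, then
\[
E_\rho(\sigma)\le C^2\big(\tfrac12\ell_m(\lambda)+A\big).
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $\lambda$ is a weighted multicurve. The
inserted cylinders have total Euclidean area $\ell_m(\lambda)$. In the
Jenkins--Strebel metric of $\lambda$, both the area and the length of
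$\lambda$ equal $\Ext_\sigma(\lambda)$. Integrating its length element over
the circles of the inserted cylinders and using Cauchy--Schwarz gives
$\Ext_\sigma(\lambda)^2\le\ell_m(\lambda)\Ext_\sigma(\lambda)$.

The map $\sigma\to m$ which collapses the cylinders to their geodesics has
energy $\frac12\ell_m(\lambda)$ on the cylinders and $A$ on the rest. Compose
it with the Lipschitz map.
\end{proof}

\section{Lipschitz maps}

Call an equivariant map $f:\tS\to X$ \emph{admissible} if it is bounded on
bounded sets. It need not be continuous. Any two admissible maps are a bounded
distance apart, and Lipschitz ones exist. Define $L(m)$ to be the infimum of
the $C\ge0$ for which there is a $b$ with
\begin{equation}\label{eq:coarse}
d(f(x),f(y))\le C\,d_m(x,y)+b\qquad(x,y\in\tS).
\end{equation}
This does not depend on $f$. Nearby hyperbolic metrics are bi-Lipschitz with
constant near $1$, so $L$ is continuous on $\Teich$. Clearly
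$\ell_\rho\le L(m)\ell_m$. Cutting geodesics into pieces of length $R$ shows
that every admissible $f$ satisfies
\begin{equation}\label{eq:subadd}
\sup_{d_m(x,y)=R}d(f(x),f(y))\ge L(m)R\qquad(R>0).
\end{equation}

The next two propositions control the additive constant in \eqref{eq:coarse},
uniformly in $m$. For real hyperbolic targets, compare the first
with~\cite{GK}. The averaging over a finite cover is as in~\cite{DT1}.

\begin{proposition}\label{prop:lip1}
Suppose that $X$ is complete and $\CAT(-1)$. If $C>L(m)$ and $C\ge1$, there is
an equivariant $C$-Lipschitz map $(\tS,d_m)\to X$.
\end{proposition}

\begin{proof}
We use the Kirszbraun theorem of Lang and Schroeder~\cite{LS}. It says that a
$1$-Lipschitz map from a subset of a geodesic space with triangles at least as
thick as hyperbolic ones, into a complete $\CAT(-1)$ space, has a
$1$-Lipschitz extension to the whole space. It applies to $(\tS,Cd_m)$, whose
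curvature is $-C^{-2}\ge-1$.

Let $f_0$ be admissible and satisfy \eqref{eq:coarse} with constants $C'<C$
and $b>0$. Put
\[
R=\frac b{C-C'},\qquad b'=2CR+b,\qquad R'=\frac{b+2b'}{C-C'} .
\]
By residual finiteness, $\Gamma$ has a subgroup $\Gamma'$ of finite index
whose nontrivial elements move every point of $\tS$ by at least $R'$. Let $Y$
be a maximal $\Gamma'$-invariant $R$-separated subset of $\tS$. Every point is
within $R$ of $Y$, and $f_0|_Y$ is $C$-Lipschitz.

Suppose that $f$ is a $\Gamma'$-equivariant $C$-Lipschitz extension of
$f_0|_Y$ to a $\Gamma'$-invariant set $Y'$, and let $x\notin Y'$. Extend $f$
to $x$ by the Kirszbraun theorem. Comparison with a nearby point of $Y$ gives
$d(f(x),f_0(x))\le b'$. Thus for $1\ne\gamma\in\Gamma'$,
\[
d(f(x),\rho(\gamma)f(x))\le C'd_m(x,\gamma x)+b+2b'\le C\,d_m(x,\gamma x).
\]
So the equivariant extension to $Y'\cup\Gamma'x$ is still $C$-Lipschitz.
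Repeat this along a dense sequence of points and extend by continuity. We
obtain a $\Gamma'$-equivariant $C$-Lipschitz map $f$ on $\tS$.

Finally send $x$ to the barycenter of the points
$\rho(\gamma)f(\gamma^{-1}x)$, for $\gamma\in\Gamma/\Gamma'$. This map is
$\Gamma$-equivariant. It is $C$-Lipschitz because the barycenter in an NPC
space is $1$-Lipschitz for the Wasserstein distance $W_1$
\cite[Theorem 6.3]{Sturm}.
\end{proof}

\begin{proposition}\label{prop:lip2}
Suppose that $X$ is NPC and $1$-hyperbolic. If $C>L(m)$ and $C\ge1$, then some
admissible map satisfies \eqref{eq:coarse} with $b=8$, and some equivariant
map $(\tS,d_m)\to X$ is $(C+K\sqrt C)$-Lipschitz.
\end{proposition}

\begin{proof}
Let $f_0$ be admissible. For $x\in\tS$ and $p\in X$ put
\[
\varphi_x(p)=\sup_{y\in\tS}\big(d(p,f_0(y))-C\,d_m(x,y)\big).
\]
This is finite and nonnegative, and $|\varphi_x-\varphi_{x'}|\le Cd_m(x,x')$.
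Choose $F(x)\in X$ equivariantly with $\varphi_x(F(x))\le\inf\varphi_x+1$. We
claim that
\begin{equation}\label{eq:center}
\varphi_x(q)\ge\varphi_x(p)+d(p,q)-7\qquad\text{for } p=F(x),\ q\in X .
\end{equation}
This is clear if $d(p,q)<4$. Otherwise take $z\in[p,q]$ with $d(p,z)=4$. The
four-point inequality for $p,q,z,f_0(y)$ gives
\[
\varphi_x(p)-1\le\varphi_x(z)
\le\max\{\varphi_x(p)-2,\ \varphi_x(q)-d(p,q)+6\},
\]
which proves the claim. Add \eqref{eq:center} for $(x,F(x'))$ and for
$(x',F(x))$. The result is $d(F(x),F(x'))\le Cd_m(x,x')+7$. Now precompose $F$
with an equivariant Borel map $\tS\to\tS$ which has locally finite image and
moves points by at most $1/(2C)$. This gives an admissible Borel map $f$
with $b=8$.

For the second assertion, let $\omega_x$ be normalized area on the ball of
radius $r=C^{-1/2}$ about $x$. Let $t=d_m(x,x')$. Translation along the line
through $x$ and $x'$ shows that $W_1(\omega_x,\omega_{x'})\le t\cosh r$. Since
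$W_1$ depends only on the difference of two measures, some optimal transport
leaves their common mass fixed. The remaining mass is at most $Kt/r$. Hence
\[
W_1(f_*\omega_x,f_*\omega_{x'})\le(C\cosh r+8K/r)\,t .
\]
The barycenter of $f_*\omega_x$ defines the required map.
\end{proof}

\section{Efficient geodesics}

Wherever $L$ is large enough, we now select a measured lamination which is
strongly stretched and which varies continuously with $m$.

\begin{proposition}\label{prop:select}
There is an absolute constant $K_*\ge1$ with the following property. Let
$0<\eps\le\frac12$, and assume one of the following:
\begin{itemize}
\item[(I)] $X$ is complete and $\CAT(-1)$, and $L_0>1$;
\item[(II)] $X$ is NPC and $1$-hyperbolic, and $L_0\ge K_*\eps^{-2}$.
\end{itemize}
On $W=\{m:L(m)>L_0\}$ there is a continuous map $\mu:W\to\ML\setminus\{0\}$
such that each $\mu(m)$ is a limit of weighted multicurves $\nu$ with
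\begin{equation}\label{eq:stretched}
\ell_\rho(\nu)\ge(1-\eps)L_0\,\ell_m(\nu).
\end{equation}
\end{proposition}

We treat both cases together, using an error parameter $\eta$. In case (I) it
is any number in $(0,1]$, and in case (II) it is $9$. In this section
$O(\eta)$ means a quantity bounded by an absolute constant times $\eta$.

In both cases $X$ is $1$-hyperbolic and satisfies
\begin{equation}\label{eq:strong}
e^{-(x|z)_w}\le e^{\eta}\big(e^{-(x|y)_w}+e^{-(y|z)_w}\big).
\end{equation}
In case (II) this is immediate. In case (I), Nica and
\v Spakula~\cite{NS} proved \eqref{eq:strong} without the factor $e^\eta$, and
that inequality implies $(\log2)$-hyperbolicity.

Suppose that $L=L(m)>1$ and $R>0$. By Propositions~\ref{prop:lip1}
and~\ref{prop:lip2} there is an admissible $f$ for which the
$\Gamma$-invariant pseudometric $D(x,y)=d(f(x),f(y))$ satisfies
\begin{equation}\label{eq:upperD}
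D(x,y)\le L\,d_m(x,y)+\eta\qquad\text{whenever }d_m(x,y)\le R .
\end{equation}

\begin{lemma}\label{lem:closing}
There is an absolute constant $K_0>0$ such that, whenever $L(m)>1$ and $T>0$,
some $\gamma\in\Gamma$ satisfies
\begin{equation}\label{eq:efficient}
\ell_m(\gamma)>2T,\qquad \ell_\rho(\gamma)>L(m)\,\ell_m(\gamma)-K_0\eta .
\end{equation}
\end{lemma}

\begin{proof}
Let $s$ be large in terms of $\eta$ and $T$. Compactness of the unit tangent
bundle of $m$ gives an $R$ with the following property. For every unit speed
geodesic $g$ of $\tS$ there are $t_0,t_1\in[s,R-s]$ with $l=t_1-t_0\ge s$, and
$\gamma\in\Gamma$, such that
\[
d_m\big(\gamma g(t_0+t),g(t_1+t)\big)\le\eta/L\qquad(|t|\le s).
\]
Choose $D$ as in \eqref{eq:upperD}. By \eqref{eq:subadd} we may choose $g$
with $D(g(0),g(R))\ge LR-\eta$. The triangle inequality then gives
$D(g(t),g(t'))=L|t-t'|+O(\eta)$ for $t,t'\in[0,R]$.

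Put $x_n=\gamma^ng(t_0)$ and $y_\pm=g(t_0\pm s)$. Take Gromov products for
$D$, based at $x_0$. Then
\[
D(x_0,x_1)=Ll+O(\eta),\quad (y_-|y_+)=O(\eta),\quad
(y_\pm|x_{\pm1})=Ls+O(\eta).
\]
Let $p_n=(x_{-n}|x_1)$. Applying \eqref{eq:strong} twice gives
\[
e^{-(y_-|y_+)}\le e^{2\eta}\big(e^{-p_1}+2e^{-Ls+O(\eta)}\big).
\]
As $s$ is large, $p_1\le K_1\eta$ with $K_1$ absolute. Invariance of $D$ gives
$(x_{-1}|x_{-n-1})=D(x_0,x_1)-p_n$. So \eqref{eq:strong} also gives
\[
e^{-p_1}\le e^{\eta}\big(e^{p_n-D(x_0,x_1)}+e^{-p_{n+1}}\big).
\]
As $s$ is large, induction yields $p_n\le(K_1+2)\eta$ for all $n\ge1$. Since
\[
D(x_0,x_{n+1})=D(x_0,x_n)+D(x_0,x_1)-2p_n,
\]
we obtain $\ell_\rho(\gamma)\ge Ll-O(\eta)$. Finally
$\ell_\rho(\gamma)/L\le\ell_m(\gamma)\le l+\eta/L$, and both inequalities in
\eqref{eq:efficient} follow.
\end{proof}

We now fix the parameters. Choose $\tau\ge1$, $\theta>0$ and $\eta$ so that,
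with $\kappa=\theta\cosh\tau$,
\begin{gather}
\tau\kappa\le\tfrac12,\qquad
4\kappa+\frac{(K_0+4)\eta+2}{L_0}\le\eps\tau,\label{eq:par1}\\
\sin^{2L_0}(\theta/2)+\cos^{2L_0}(\theta/2)<e^{-(K_0+3)\eta}.\label{eq:par2}
\end{gather}
In case (I), take $\tau=(K_0+8)/\eps$, then $\theta$ small, then $\eta$ small.
This works because the left side of \eqref{eq:par2} is less than $1$. In case
(II), take $\tau=1$ and $\theta=\eps/16$. The left side of \eqref{eq:par2} is
at most $2e^{-L_0\theta^2/4}$, so all the conditions hold if $K_*$ is large.

The left side of \eqref{eq:par2} decreases as the angle increases to $\pi/2$.
We may therefore fix $T\ge\tau$ so large that
\begin{equation}\label{eq:par3}
\big(\sin\tfrac\alpha2+e^{-T}\big)^{2L}+\big(\cos\tfrac\alpha2+e^{-T}\big)^{2L}
<e^{-(K_0+3)\eta}
\end{equation}
for all $\alpha\in[\theta,\pi/2]$ and $L=L_0$, and hence for all $L\ge L_0$.

Call a conjugacy class $\gamma$ \emph{efficient at $m\in W$} if it satisfies
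\eqref{eq:efficient}. This is an open condition on $m$. An efficient class
need not be simple.

Fix $m\in W$ and a finite set $\mathcal F$ of classes efficient at $m$. Let
$\Theta\subset S$ be the union of their closed geodesics. By a \emph{line} we
mean a lift to $\tS$ of one of these geodesics. Choose $D$ as in
\eqref{eq:upperD}, with $R\ge\ell_m(\gamma)$ for all $\gamma\in\mathcal F$.
Let $g$ be a line lifting $\gamma$, with any unit speed parametrization. For
$0\le t\le2T$ we have
$\ell_\rho(\gamma)\le D(g(0),g(t))+L(\ell_m(\gamma)-t)+\eta$. Thus
\begin{equation}\label{eq:lowerD}
D(g(0),g(t))\ge Lt-(K_0+1)\eta\qquad(0\le t\le2T).
\end{equation}

\begin{lemma}\label{lem:angle}
If two lines cross, the smaller angle between them is less than $\theta$.
\end{lemma}

\begin{proof}
Let $g$ and $h$ cross at $g(0)=h(0)$, with angle $\alpha\le\pi/2$. Put
$x=g(T)$, $z=g(-T)$, $y=h(T)$ and $w=h(-T)$. Inequality \eqref{eq:strong} can
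be written
\[
e^{(D(x,z)+D(y,w))/2}\le
e^\eta\big(e^{(D(x,y)+D(z,w))/2}+e^{(D(y,z)+D(x,w))/2}\big).
\]
The distance $a=d_m(x,y)=d_m(z,w)$ satisfies
$\sinh\frac a2=\sinh T\sin\frac\alpha2$, so
$e^{a/2}\le1+e^T\sin\frac\alpha2$. The same holds for the other two sides,
with cosine in place of sine. Substituting \eqref{eq:upperD} and
\eqref{eq:lowerD} and dividing by $e^{2LT}$ gives the negation of
\eqref{eq:par3}. Hence $\alpha<\theta$.
\end{proof}

Regard $\Theta$ as a graph with vertices at the crossing points. By the lemma,
the half-edges at each vertex form two nearly opposite groups. A \emph{train
path} is a bi-infinite unit speed edge path in $\Theta$, or in its lift, which
passes from one group to the other at every vertex. It may change lines many
times in a short interval. The next lemma shows that this costs little.

\begin{lemma}\label{lem:train}
Every train path $\beta$ in $\tS$ satisfies
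\[
D(\beta(0),\beta(n\tau))\ge(1-\eps)L\,n\tau\qquad(n\ge0).
\]
\end{lemma}

\begin{proof}
Let $g$ be the line along which $\beta$ leaves $\beta(0)=g(0)$. Use Fermi
coordinates $(s,r)$ about $g$, in which the metric is
$\cosh^2r\,ds^2+dr^2$. Put $y=\sinh r$. Along any unit speed geodesic
$y''=y$, so $(y')^2-y^2$ is constant. The constant is $\sin^2\alpha$ if the
geodesic crosses $g$ at angle $\alpha$, and is nonpositive otherwise. By
Lemma~\ref{lem:angle}, $(y')^2\le y^2+\theta^2$ along $\beta$. Since $y(0)=0$,
\[
|r|\le|y|\le\theta\sinh|t|\le\kappa,\qquad
|r'|\le|y'|\le\theta\cosh t\le\kappa\qquad(|t|\le\tau).
\]
On this interval $\beta$ makes an angle at most $\pi/6$ with $\pm\partial_s$.
It turns by less than $\theta\le\frac12$ at each vertex, so the sign never
changes. From $(s')^2=(1-(r')^2)/(1+y^2)$ we get $1-\kappa^2\le s'\le1$. Hence
\[
d_m(\beta(\pm\tau),g(\pm\tau))\le\kappa+\tau\kappa^2\le2\kappa .
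\]

Apply this at each point $x_j=\beta(j\tau)$. By \eqref{eq:upperD} and
\eqref{eq:lowerD},
\[
D(x_j,x_{j+1})\le L\tau+\eta,\qquad
D(x_{j-1},x_{j+1})\ge2L\tau-4L\kappa-(K_0+3)\eta .
\]
With $a=(1-\eps)L\tau$, condition \eqref{eq:par1} now gives
\[
D(x_{j-1},x_{j+1})\ge\max\{D(x_{j-1},x_j),D(x_j,x_{j+1})\}+2+a .
\]
We finish with Gromov's local-to-global argument. The triangle inequality
gives $D(x_0,x_1)\ge a$. The four-point inequality gives
\[
D(x_0,x_j)+a\le\max\{D(x_0,x_{j-1}),D(x_0,x_{j+1})\}.
\]
By induction, $D(x_0,x_{j+1})\ge D(x_0,x_j)+a$ for all $j\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:select}]
Keep $m$ and $\mathcal F$ fixed for the moment. By Lemma~\ref{lem:train} and
\eqref{eq:coarse}, train paths are uniform quasigeodesics of $\tS$. We can
therefore apply Thurston's train track construction to $\Theta$, as follows.

Let $w=(w_\gamma)_{\gamma\in\mathcal F}$ be nonnegative weights, not all zero.
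Replace each edge of $\Theta$ by a foliated band, whose width is the sum of
the $w_\gamma$ for which the geodesic of $\gamma$ contains that edge. A
component without vertices becomes an annulus. At each vertex the two groups
of bands have the same total width. Glue them, preserving order and transverse
measure. The nonsingular leaves are simple and disjoint in $S$, and they
follow train paths. So their lifts straighten to geodesics which do not cross.
The transverse measure then defines a nonzero measured lamination $\mu(m,w)$.
It has three properties.

First, $\mu(m,w)$ is continuous in $w$. The measure of the leaves following a
given finite edge path is the length of an interval whose endpoints are
continuous piecewise linear functions of $w$. So the induced measure on train
paths is weakly continuous in $w$. Since train paths are uniform
quasigeodesics, the straightening map to the space of geodesics of $\tS$ is
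continuous and proper. Thus $\mu(m,w)$ is continuous as a geodesic current,
and hence in $\ML$ \cite{Bonahon}.

Second, $\mu(m,w)$ is a limit of weighted multicurves satisfying
\eqref{eq:stretched}. Indeed, if $w$ is rational then all nonsingular leaves
are closed. A closed leaf $c$ follows a periodic train path, of length $l$
say. Lemma~\ref{lem:train} gives
$\ell_\rho(c)\ge(1-\eps)Ll\ge(1-\eps)L_0\ell_m(c)$.

Third, $\mu(m',w)=\mu(m,w)$ for all $w$ and all $m'$ in a neighborhood of $m$.
To see this, surround the vertices of $\Theta$ by small disjoint rectangles.
Choose each so that all strands run from its left side to its right side,
transversely to its vertical segments. For $m'$ near $m$, the classes in
$\mathcal F$ are still efficient and their geodesics are $C^1$-close to the
old ones. Outside the rectangles the graph changes only by an isotopy. Inside
a rectangle a multiple point may split into several crossings, but every train
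path still runs from left to right. Since leaves are disjoint, they join the
two sides by the unique correspondence which preserves order and measure. So
the lamination is unchanged.

By Lemma~\ref{lem:closing}, the open sets
$U_\gamma=\{m\in W:\gamma\text{ is efficient at }m\}$ cover $W$. Take a
locally finite partition of unity $(w_\gamma)$ on $W$, with the support of
$w_\gamma$ contained in $U_\gamma$. Put $\mu(m)=\mu(m,w(m))$. Classes of
weight zero have no effect on the construction. So near any point of $W$ we
may use one finite set $\mathcal F$, and the three properties prove the
proposition.
\end{proof}

\section{The energy estimates}

\begin{proposition}\label{prop:fixed}
Assume the hypotheses of Proposition~\ref{prop:select}, and let $L_1>L_0$.
Every $\sigma\in\Teich$ can be written $\sigma=\gr_\lambda m$ with
\[
L(m)<L_1,\qquad (1-\eps)^2L_0^2\,\ell_m(\lambda)\le2\Lambda_\rho(\sigma).
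\]
\end{proposition}

\begin{proof}
Choose $N>0$ with $(1-\eps)^2L_0^2N^2>2A\Lambda_\rho(\sigma)$. Let
$\psi:[0,\infty)\to[0,N]$ be continuous, equal to $0$ on $[0,L_0]$ and to $N$
on $[L_1,\infty)$. The set
$\mathcal B=\{\lambda\in\ML:\ell_\sigma(\lambda)\le N\}$ is homeomorphic to a
closed ball. For $\lambda\in\mathcal B$ put $m=\gr_\lambda^{-1}\sigma$, and
define
\[
\Psi(\lambda)=
\begin{cases}
\psi(L(m))\,\dfrac{\mu(m)}{\ell_\sigma(\mu(m))}&\text{if }m\in W,\\[2mm]
0&\text{otherwise.}
\end{cases}
\]
By Theorem~\ref{thm:SW} and Proposition~\ref{prop:select}, $\Psi$ is a
continuous map $\mathcal B\to\mathcal B$. Brouwer's theorem gives a fixed
point $\lambda$, and $\ell_\sigma(\lambda)=\psi(L(m))$.

If $\lambda=0$, both conclusions hold. Otherwise $\lambda$ is a multiple of
$\mu(m)$, so it is a limit of weighted multicurves satisfying
\eqref{eq:stretched}. Using these in the definition of $\Lambda_\rho$, and
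then Lemma~\ref{lem:graft} and \eqref{eq:lengtharea}, we get
\[
\frac{2\Lambda_\rho(\sigma)}{(1-\eps)^2L_0^2}
\ge\frac{\ell_m(\lambda)^2}{\Ext_\sigma(\lambda)}
\ge\ell_m(\lambda)\ge\Ext_\sigma(\lambda)\ge\frac{\ell_\sigma(\lambda)^2}{A}.
\]
This contains the second conclusion. It also shows that
$\ell_\sigma(\lambda)<N$, and hence that $L(m)<L_1$.
\end{proof}

The inequalities of Theorem~A are contained in the following statement. The
optimality of the constant is proved in \S\ref{sec:sharp}.

\begin{thm}\label{thm:model}
Let $X$ be complete and $\CAT(-1)$. Every $\sigma\in\Teich$ can be written
$\sigma=\gr_\lambda m$ with $L(m)\le1$, $E_\rho(m)\le A$, and
\[
\tfrac12\ell_m(\lambda)\le\Lambda_\rho(\sigma)\le E_\rho(\sigma)
\le\tfrac12\ell_m(\lambda)+A .
\]
\end{thm}

\begin{proof}
Apply case (I) of Proposition~\ref{prop:fixed} with $\eps\to0$ and
$L_0,L_1\to1$. The resulting laminations satisfy
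$\ell_\sigma(\lambda)^2\le A\ell_m(\lambda)\le8A\Lambda_\rho(\sigma)$. So a
subsequence converges, and so do the points $m=\gr_\lambda^{-1}\sigma$. In the
limit $L(m)\le1$ and $\frac12\ell_m(\lambda)\le\Lambda_\rho(\sigma)$.

By Proposition~\ref{prop:lip1} there is an equivariant $C$-Lipschitz map
$(\tS,d_m)\to X$ for every $C>1$. Lemma~\ref{lem:graft}, applied to $\lambda$
and to $0$, gives the two upper bounds for the energy. The remaining
inequality is Lemma~\ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Rescale $X$ so that $\delta=1$. Apply case (II) of
Proposition~\ref{prop:fixed} with $L_0=K_*\eps^{-2}$ and $L_1=L_0+1$. By
Proposition~\ref{prop:lip2}, there is an equivariant map $(\tS,d_m)\to X$ with
Lipschitz constant at most $(1+K\eps)L_0$. Lemma~\ref{lem:graft} gives
\[
E_\rho(\sigma)\le(1+K\eps)^2
\Big(\frac{\Lambda_\rho(\sigma)}{(1-\eps)^2}+L_0^2A\Big).
\]
Since $\Lambda_\rho\le E_\rho$, it follows that
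\[
E_\rho-\Lambda_\rho\le K\big(\eps E_\rho+\eps^{-4}A\big)
\qquad(0<\eps\le\tfrac12).
\]
Where $E_\rho\ge32A$, take $\eps=(A/E_\rho)^{1/5}$. Elsewhere
$E_\rho\le2A^{1/5}E_\rho^{4/5}$, and there is nothing to prove.
\end{proof}

\section{Properness and growth}

Theorem~B says that a nearly minimizing map of large energy spends almost all
of it in the horizontal direction of some Jenkins--Strebel differential.
Stretching the surface in that direction lowers the energy at nearly the
greatest rate allowed by \eqref{eq:qi}.

\begin{proof}[Proof of Theorem~D]
Let $K'=(16K)^5$, where $K$ is the constant of Theorem~B. Suppose that
$E=E_\rho(\sigma)>B$. Then
\[
E-\Lambda_\rho(\sigma)\le\omega,\qquad\text{where }
\omega=\tfrac1{16}B^{1/5}E^{4/5}.
\]
Choose $\nu$ with
$\frac12\ell_\rho(\nu)^2/\Ext_\sigma(\nu)\ge E-\frac32\omega$, and choose a
Lipschitz equivariant map $u$ of energy at most $E+\frac12\omega$. In the flat
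coordinates of $\nu$ put $H=\frac12\int|u_x|^2$ and $V=\frac12\int|u_y|^2$.
Lemma~\ref{lem:lower} gives $H\ge E-\frac32\omega$, so $V\le2\omega$.

Let $\sigma'$ be the conformal structure with coordinates $2x+iy$. Then
$e^{2\dt(\sigma,\sigma')}=2$, and using $u$ as a competitor gives
\begin{equation}\label{eq:descent}
E_\rho(\sigma')\le\frac H2+2V\le\frac E2+4\omega
=\frac E2\Big(1+\frac12\Big(\frac BE\Big)^{1/5}\Big)\le\frac34E .
\end{equation}
Repeat this step until the first time, $n\ge1$, at which we reach $Z$. In
particular $Z\neq\emptyset$, and $e^{2\dt(\sigma,Z)}\le2^n$. Let
$E_0=E,E_1,\dots,E_n$ be the successive energies. For $j<n$ we have
$E_j>(4/3)^{n-1-j}B$. So \eqref{eq:descent} gives
\[
B<E_{n-1}\le2^{1-n}E\prod_{i\ge1}\Big(1+\frac12\Big(\frac34\Big)^{i/5}\Big).
\]
The product converges, which proves the lower bound. The upper bound follows
from \eqref{eq:qi}.
\end{proof}

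\begin{proof}[Proof of Theorem~C]
We first compute the two limits. Put
\[
\alpha=\frac12\inf_c\frac{\ell_\rho(c)^2}{\Ext_{\sigma_0}(c)} .
\]
By \eqref{eq:kerckhoff},
\begin{equation}\label{eq:growth}
\alpha\,e^{2\dt(\sigma_0,\sigma)}\le\Lambda_\rho(\sigma)
\le\Lambda_\rho(\sigma_0)\,e^{2\dt(\sigma_0,\sigma)} .
\end{equation}
With Theorem~B, this shows that the lower limit is at least $\alpha$ and the
upper limit is at most $\Lambda_\rho(\sigma_0)$.

Given $\nu$, obtain $\sigma_t$ from $\sigma_0$ by multiplying the heights of
the Jenkins--Strebel cylinders of $\nu$ by $e^{2t}$. Then
$\dt(\sigma_0,\sigma_t)=t$ and
$\Ext_{\sigma_t}(\nu)=e^{-2t}\Ext_{\sigma_0}(\nu)$. Lemma~\ref{lem:lower},
applied along all these rays, shows that the upper limit is at least
$\Lambda_\rho(\sigma_0)$.

Now let $\nu=c$ be a single curve; compare~\cite{Slegers,KWZ} for this step.
The surface $\sigma_t$ is obtained by inserting a cylinder of modulus less
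than $e^{2t}/\Ext_{\sigma_0}(c)$ along a horizontal circle of $\sigma_0$. Let
$l>\ell_\rho(c)$. Map the lifts of that circle equivariantly to $X$, at
constant speed and with length at most $l$ per period. Extend this to a
Lipschitz equivariant map on $\sigma_0$ by geodesic coning over a
triangulation. Then extend it over the inserted cylinder so that it is
constant on vertical segments. This gives
\[
E_\rho(\sigma_t)\le\text{const}+\frac{l^2e^{2t}}{2\Ext_{\sigma_0}(c)} .
\]
So the lower limit is at most $\alpha$.

We turn to the equivalences. The functions $\ell_{\sigma_0}^2$ and
$\Ext_{\sigma_0}$ are comparable on $\ML$, by homogeneity and compactness. So
(2) says exactly that $\alpha>0$. It implies (3) by \eqref{eq:growth}, and (3)
implies (1). If (1) holds, then the set $Z$ of Theorem~D is compact. That
theorem then shows that the lower limit $\alpha$ is positive, which is (2).

Finally, suppose that $X$ is $\CAT(-1)$ and that $\{E_\rho\le A\}$ is compact.
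By Theorem~\ref{thm:model}, the closed set $\{E_\rho\le t\}$ lies in the image
under grafting of the compact set
\[
\{(\lambda,m):E_\rho(m)\le A,\ \ell_m(\lambda)\le2t\}.
\]
Hence $E_\rho$ is proper. The converse is trivial.
\end{proof}

\section{Parabolics and the optimal constant}\label{sec:sharp}

Let $P$ be a pants decomposition of $S$. There is a discrete embedding
$\rho:\Gamma\to\PSLtC$ for which every curve of $P$ is
parabolic~\cite{Maskit}. The group of each pair of pants then preserves a
plane in $\rhthree$, with quotient a thrice-punctured sphere of area $2\pi$.
Fix $m\in\Teich$ and put $\sigma_t=\gr_{tP}m$. The next proposition completes
the proof of Theorem~A.

\begin{proposition}
As $t\to\infty$, we have $\Lambda_\rho(\sigma_t)\to0$ and
$E_\rho(\sigma_t)\to A$.
\end{proposition}

\begin{proof}
In this proof $t\ge2$, and $K$ may depend on $\rho$, $P$ and $m$. Fix a
Lipschitz equivariant map $f:(\tS,d_m)\to\rhthree$. The curves of $P$ are
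parabolic. So $f$ sends the ends of a segment of length $s$ in a lift of $P$
to points at most $K+2\log(1+s)$ apart.

Let $c$ be a simple closed geodesic not in $P$. It is cut by $P$ into $i(c,P)$
simple arcs. An arc of length $l$ is homotopic, with fixed endpoints, to a
path in three pieces. The middle piece is one of the finitely many simple
common perpendiculars in a pair of pants. The other two run along $P$ and have
length at most $l+K$. So $f$ sends the ends of a lift of the arc to points at
distance at most
\[
K+4\log(1+l)\le K+4\log t+4l/t .
\]
Summing over the arcs,
\[
\ell_\rho(c)\le K\,\frac{\log t}{t}\,\max\{t\,i(c,P),\ \ell_m(c)\}.
\]
This also holds for $c$ in $P$. Consider the conformal metric on $\sigma_t$
which is hyperbolic on the pants and Euclidean on the cylinders. Every curve
homotopic to $c$ has length at least $\max\{t\,i(c,P),\ell_m(c)\}$ in this
metric, and the area is at most $Kt$. Therefore
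$\Lambda_\rho(\sigma_t)\le K(\log t)^2/t$, which tends to $0$.

By Theorem~\ref{thm:model}, $\limsup E_\rho(\sigma_t)\le A$. Let $u_t$ be a
Lipschitz equivariant map with energy at most $E_\rho(\sigma_t)+1/t$. Each
inserted cylinder has modulus at least $t/K$. By Cauchy--Schwarz it contains a
horizontal circle whose image has length at most $Kt^{-1/2}$ per period. These
circles cut $S$ into $|\chi(S)|$ pairs of pants.

On each pair of pants, compose $u_t$ with the nearest point projection to the
corresponding invariant plane. This does not increase energy. It gives a map
to the thrice-punctured sphere which is an isomorphism on fundamental groups.
The boundary circles go to loops about the three cusps with lengths tending to
$0$, so their images leave every compact set. Over any given compact set the
map therefore has degree $\pm1$ for large $t$. Its area, and hence its energy,
is at least $2\pi-o(1)$. Summing over the pants gives
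$\liminf E_\rho(\sigma_t)\ge A$.
\end{proof}

\section{When $X$ contains a flat plane}

Hyperbolicity of $X$ cannot be omitted from our theorems.

\begin{proposition}
Let $X$ be a symmetric space of noncompact type and rank at least two, and let
$\sigma\in\Teich$. There are actions $\rho$ on $X$ with $E_\rho(\sigma)$
arbitrarily large and $\Lambda_\rho(\sigma)\le\frac12E_\rho(\sigma)$.
\end{proposition}

\begin{proof}
Some group of isometries isomorphic to $\C$ acts by translations on a flat
plane in $X$. Let $\Gamma$ act through this group by the periods of a nonzero
holomorphic $1$-form $\omega$ on $\sigma$. A primitive of $\omega$ is a
conformal harmonic map, so $E_\rho(\sigma)$ is the area of the metric
$|\omega|$. Lengths in this metric dominate $\ell_\rho$, so
$2\Lambda_\rho(\sigma)$ is at most the same area. Now rescale $\omega$.
\end{proof}

The next example makes the energy proper by adding a one-dimensional factor to
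the target. Wentworth and Wolf~\cite{WW} used this device with a tree as the
added factor.

\begin{proposition}
There is a discrete embedding $\rho$ of $\Gamma$ in the isometry group of
$\rhthree\times\R$ for which $E_\rho$ is proper, but conditions {\rm(2)} and
{\rm(3)} of Theorem~C fail.
\end{proposition}

\begin{proof}
Choose a nonseparating curve $a$ and a separating curve $b$ which together
fill $S$. The product of Dehn twists $\phi=T_aT_b^{-1}$ is
pseudo-Anosov~\cite{ThurstonBull}, so its mapping torus is
hyperbolic~\cite{Otal}. Let $\rho_1:\Gamma\to\PSLtC$ be the holonomy of the
fiber. Then $E_{\rho_1}$ is $\phi$-invariant, and it is proper on
$\Teich/\langle\phi\rangle$ by \cite[Theorem C]{GW}.

Choose $\xi\in H^1(S;\R)$ with $\xi(a)\ne0$, and let $\Gamma$ act on $\R$ by
the translations $\xi$. For $\rho=(\rho_1,\xi)$ we have
$E_\rho=E_{\rho_1}+E_\xi$. For each $\sigma$, the energy $E_\xi(\sigma)$ is a
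positive definite quadratic form in $\xi$. Also $(\phi^n)^*\xi=\xi+n\xi'$ with
$\xi'\neq0$. So $E_\xi(\phi^n\sigma)$ is comparable to $1+n^2$, uniformly for
$\sigma$ in a compact set.

A sublevel set of $E_\rho$ lies in $\bigcup_n\phi^n\mathcal K$ for some
compact $\mathcal K$. By the last estimate it meets only finitely many of
these translates. Hence $E_\rho$ is proper.

On the other hand, $E_\rho(\phi^n\sigma_0)$ grows quadratically in $n$, while
$\dt(\sigma_0,\phi^n\sigma_0)$ grows linearly. So (3) fails. The infinitely
many separating curves $\phi^n(b)$ all have translation length
$\ell_{\rho_1}(b)$, so (2) fails too.
\end{proof}

\section{Open questions}

For irreducible representations in $\PSLtr$, the energy is proper only in the
Fuchsian case \cite[Proposition 3.5]{DT2}. We have not been able to decide
whether proper energy forces an arbitrary representation in $\PSLtC$ to be
quasi-Fuchsian. Theorem~C turns this into a question about lengths alone: must
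a representation in $\PSLtC$ which satisfies condition (2) be a discrete
embedding? The examples of~\cite{MW,RA} show that a positive answer would have
to use more than negative curvature.

We do not claim that the exponent $4/5$ in Theorem~B is optimal. Any exponent
less than $1$ would suffice for Theorems~C and~D, and it would be interesting
to know the true order of $E_\rho-\Lambda_\rho$ for hyperbolic NPC spaces.

\end{document}
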